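\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\NEXP}{\mathbf{NEXP}}
\newcommand{\NTIME}{\mathbf{NTIME}}
\newcommand{\FEPAD}{\mathbf{FEPAD}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Lad}{\operatorname{Lad}}
\newcommand{\band}{\mathbin{\&}}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.}\ }

\title{Tight Bounds for Existential Presburger Arithmetic with Divisibility,\\ and the Adleman--Manders Conjecture}
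\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the complexity of existential Presburger arithmetic with divisibility (EPAD) depends on the number of divisibility atoms and on the number of variables. If either number is at most $k$, satisfiability of a formula of size $n$ is decidable in nondeterministic time $2^{O(k)}n^{O(1)}$. Conversely, every problem with this nondeterministic running time reduces to conjunctions with $O(k)$ atoms and variables. This sharpens the $\NEXP$-completeness theorem of Barros, Cadilhac, and P\'erez. It follows, unconditionally, that the nondeterministic time complexity of EPAD is $2^{\Theta(n/\log n)}$, and that logarithmically many divisibilities is the threshold for membership in $\NP$.

The lower bound requires verifying a computation with a constant number of multiplications. We achieve this by proving the Adleman--Manders conjecture $\DD=\NP$: every set in $\NP$ is defined by one Diophantine equation whose unknowns have polynomial bit length. The upper bound comes from a normalization in which each step multiplies the logarithmic height of a subspace of equations by an absolute constant.
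\end{abstract}

\section{Introduction}

Existential Presburger arithmetic with divisibility (EPAD) is the existential theory of $(\Z;0,1,+,\le,\mid)$. An atom either compares two affine terms or asserts that one divides the other. Lipshitz~\cite{Lip78} and Bel'tyukov~\cite{Bel} showed that the theory is decidable, and Lechner, Ouaknine, and Worrell placed it in $\NEXP$~\cite{LOW}. Barros, Cadilhac, and P\'erez recently proved it $\NEXP$-complete~\cite{BCP}. On the other hand, the problem is in $\NP$ for a fixed number of divisibilities or of variables~\cite{Lip81,LOW}.

These results describe the two ends of a range. They locate the exponent of the running time only up to a polynomial, and they do not say how many divisibilities it takes to leave $\NP$. Our main result covers the whole range, with bounds that match up to a constant factor in the exponent. Its proof is completed in Section~\ref{sec:final}.

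\begin{theorem}[Main theorem]\label{thm:main}\leavevmode
\begin{enumerate}
\item[(a)] Satisfiability of EPAD formulas of size $n$ that have at most $k$ divisibility atoms, or at most $k$ variables, is decidable in nondeterministic time $2^{O(k)}n^{O(1)}$.
\item[(b)] Let $\kappa(n)\ge1$ be polynomially bounded and computable in time polynomial in $n$. Every language in $\NTIME(2^{O(\kappa(n))}n^{O(1)})$ has a polynomial-time many-one reduction to EPAD satisfiability that maps inputs of length $n$ to conjunctions with $O(\kappa(n))$ variables and $O(\kappa(n))$ atoms.
\end{enumerate}
\end{theorem}

Polynomial $\kappa$ recovers the main theorem of~\cite{BCP}.

\paragraph{Overview of the lower bound.}
With $O(k)$ atoms we can define a number of $2^k$ bits, and each multiplication of numbers of that length costs a constant number of further atoms. It therefore suffices to verify a computation by a fixed number of multiplications on polynomially long integers. Whether this is possible is a question of Adleman and Manders~\cite{AM}. Their class $\DD$ consists of the sets $R\subseteq\N$ for which there are polynomials $P$ and $q$ with
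\[
 a\in R\iff \exists z_1,\dots,z_m\in\N\ \bigl(z_1,\dots,z_m<2^{q(\len(a))}\ \wedge\ P(a,z_1,\dots,z_m)=0\bigr),
\]
where $\len$ denotes bit length. Clearly $\DD\subseteq\NP$. They conjectured equality, and to our knowledge this has remained open; see~\cite{Knop}. We prove it in Section~\ref{sec:primes}.

\begin{theorem}\label{thm:DNP}
$\DD=\NP$.
\end{theorem}

\paragraph{Overview of the upper bound.}
As in~\cite{Lip78,LOW}, we replace divisibilities with bounded quotients by equations until the system becomes \emph{increasing}. Increasing systems are decidable in $\NP$ by a theorem of D\'efossez, Haase, Mansutti, and P\'erez~\cite{DHMP}. We keep all equations in the original coordinates and bound the height of their span. This limits both the number of steps and the cost of each step.

\paragraph{Consequences.}
The first corollary needs no complexity-theoretic assumption.

\begin{corollary}\label{cor:tight}\leavevmode
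\begin{enumerate}
\item[(i)] There are constants $c,\varepsilon>0$ such that EPAD satisfiability belongs to $\NTIME(2^{cn/\log n})$ and does not belong to $\NTIME(2^{\varepsilon n/\log n})$.
\item[(ii)] Satisfiability of formulas of size $n$ with $O(\log n)$ divisibility atoms is in $\NP$. If $\kappa(n)/\log n\to\infty$, then satisfiability of formulas with at most $\kappa(n)$ divisibility atoms is not in $\NP$. Both statements also hold for variables in place of divisibility atoms.
\end{enumerate}
\end{corollary}

The class $\FEPAD$ of~\cite{BCP} consists of the functions from Boolean strings to $\N$ whose graphs are defined by polynomial-time uniform families of EPAD formulas. That paper shows that it contains all deterministic exponential-time functions. We identify the class.

\begin{corollary}\label{cor:fepad}
A function $f$ is in $\FEPAD$ if and only if some nondeterministic $2^{n^{O(1)}}$-time transducer has an accepting run on every input $x$ and outputs $f(x)$ on every such run.
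\end{corollary}

\paragraph{Relation to Diophantine complexity.}
Adleman and Manders showed that exponentiation is in $\DD$~\cite{AM}. Kent and Hodgson characterized $\NP$ using additional bounded universal quantifiers~\cite{KH}, and Jones and Matiyasevich did so using bitwise conjunction as an additional operation~\cite{JM}. The usual Diophantine definition of bitwise conjunction passes through exponentially long binomial coefficients. Our contribution to Theorem~\ref{thm:DNP} is a definition with polynomially long witnesses. It uses Julia Robinson's method of reading coefficients from digits~\cite{Rob52}. It also uses the idea of Manders and Adleman of storing one bit in the residue modulo each of many prime powers~\cite{MA}, which is central to~\cite{BCP} as well.

\section{Background and Technical Overview}

\subsection{Where the Polynomial Loss Occurs}

The reduction of~\cite{BCP} has two sources of overhead. Its Fermat ladder uses $O(t\log t)$ atoms to multiply by $2^{2^t}$, and a ladder is invoked for every product. Section~\ref{sec:ladder} gives a variant with three divisibilities per stage, and a product gadget that needs no ladder of its own.

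The second source is harder to remove. The Manders--Adleman encoding needs a weighted sum over many primes. In~\cite{BCP}, this constant is produced by a polynomial-size circuit that evaluates a quantified Boolean formula. We need a sum of the same kind from a constant number of operations.

\subsection{From Wallis Integrals to Bit Strings}

With exponentiation and division, one can extract the constant term of a Laurent polynomial, and hence integrate a trigonometric polynomial. Write $\langle\cdot\rangle$ for the mean over $\theta\in[0,\pi]$. Wallis's formulas give
\begin{equation}\label{eq:wallis}
 \langle\sin^{2m}\theta\rangle\,\langle\sin^{2m-1}\theta\rangle=\frac1{\pi m}\qquad(m\ge1).
\end{equation}
For large $m$, the odd power is exponentially close to an explicit polynomial in $\cos^2\theta$. Thus \eqref{eq:wallis} converts a geometric series into the series of the logarithm.

Logarithms let us check a guessed approximation of $(1+1/Q)^C$ even when the exponent $C$ is exponentially large. The digits of that number are binomial coefficients $\binom Cj$. These provide interpolation, and hence sums $\sum_nG(n)y^n$ for polynomials $G$ of large degree (Section~\ref{sec:log}). One such sum serves as the Manders--Adleman weight. It turns a product of primes into the polynomial $\sum_pY^p$ over its prime factors, from which we obtain arbitrary bit strings (Section~\ref{sec:primes}).

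\subsection{Heights of Quotient Equations}

A quotient equation is costly when the quotient is large or has a large denominator. Its size is controlled by the extreme rays of a cone. Its denominator is a product of lattice indices, one for each use of transitivity of divisibility. This product telescopes, so the height of the earlier equations enters it only once. All equations lie in the span of the constant $1$ and the terms of the divisibility atoms, which bounds their number (Section~\ref{sec:norm}).

\paragraph{Discussion.}
We do not determine the constants in the exponents. The lower bound uses inequalities, and we make no claim about the theory without order. Among the applications treated in~\cite{BCP}, word equations with length constraints have since been shown undecidable by Gambhir~\cite{Gam}.

\section{Preliminaries and Concise Definitions}\label{sec:prelim}

\paragraph{Conventions.}
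Formulas are strings over a fixed alphabet, with coefficients in binary. EPAD formulas may negate any atom, and $0\mid M$ means $M=0$. We write $\len(a)\ge1$ for the number of binary digits of $|a|$, and add these lengths over a tuple. Rationals are represented by pairs of integers.

Each argument of a relation is declared \emph{unary} or \emph{binary}. Unary arguments are natural numbers. The \emph{size} $\|a\|$ of a tuple is $2$ plus the sum of the values of its unary entries and the lengths of its binary entries. Arguments are binary unless declared otherwise.

\begin{definition}
An \emph{exponential formula} is an existential formula over $\Z$ built with $\wedge$ and $\vee$ from polynomial equations, polynomial inequalities, and \emph{power atoms}, which assert $y\ge2$, $z\ge0$, and $x=y^z$. A relation is \emph{concise} if it is defined by one exponential formula in which every tuple $a$ of the relation has witnesses of length $\|a\|^{O(1)}$. A partial function is concise if its graph is concise and its value at $a$ has length $\|a\|^{O(1)}$.
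\end{definition}

The formula must be sound for witnesses of any length. Concise relations are therefore closed under conjunction, disjunction, and existential quantification over witnesses of polynomial size. Concise functions are closed under composition, provided that values passed as unary arguments are polynomially bounded. Rational arithmetic, rounding, remainders, $\len$, and coprimality (by B\'ezout's identity) are concise. So is $y^n$ for rational $y$ and unary $n$.

Power atoms can be removed once the witnesses are bounded. The following is a form of the exponentiation theorem of~\cite{AM}.

\begin{lemma}[Removing powers]\label{lem:pow}
Let $R$ be a concise relation with binary arguments. There are an integer polynomial $P(\omega,a,\mathbf z)$ and a constant $c$ such that, for all $\omega\ge1$ and all $a$:
\begin{enumerate}
\item[(i)] if $R(a)$, then $P=0$ has an integer solution with $\len(\mathbf z)\le(\len(\omega)+\len(a))^c$;
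\item[(ii)] if $P=0$ has an integer solution with all $|z_i|\le2^\omega$, then $R(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $A\ge3$, put $\alpha_0=0$, $\alpha_1=1$, and $\alpha_{n+1}=A\alpha_n-\alpha_{n-1}$. The solutions of $u^2-Auv+v^2=1$ with $0\le v<u$ are exactly the pairs $(\alpha_{n+1},\alpha_n)$~\cite[Section~2.1]{Mat}. Induction gives $(A-1)^n\le\alpha_{n+1}\le A^n$ and
\[
 \alpha_n\equiv n\pmod{A-2},\qquad y^n\equiv\alpha_{n+1}-(A-y)\alpha_n\pmod{Ay-y^2-1}.
\]
Let $\Pi(A,u,v)$ say that $(u,v)$ is such a solution and $A-2\mid v-z$. If $u\le2^\omega$, the index $n$ of the solution is at most $\omega$. If also $A-2>\max(\omega,z)$, then $n=z$.

Put $A_0=\omega+y+z+3$ and $A=A_0+u_0$. Replace a power atom by
\[
 y\ge2,\quad z\ge0,\quad \Pi(A_0,u_0,v_0),\quad \Pi(A,u,v),\quad x=\bigl(u-(A-y)v\bigr)\bmod(Ay-y^2-1).
\]
For witnesses bounded by $2^\omega$, both indices equal $z$. Then $y^z\le u_0<Ay-y^2-1$, so $x=y^z$. Conversely, if $x=y^z$, then $z\le\len(x)$, and the solutions of index $z$ have length polynomial in $\len(\omega,x,y)$.

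Finally, express inequalities by four squares, disjunctions by products, and conjunctions by sums of squares. The additional witnesses have polynomial length.
\end{proof}

\begin{definition}
Let $a$ range over a concise set, and let $r$ be fixed. A family of Laurent polynomials $P_a\in\Q[X_1^{\pm1},\dots,X_r^{\pm1}]$ is \emph{bounded} if there is a concise function $c_a\ge1$ such that $c_aP_a$ has integer coefficients of length $\|a\|^{O(1)}$ and exponents of absolute value $\|a\|^{O(1)}$. It is \emph{concise} if, in addition, $(a,x)\mapsto P_a(x)$ is concise on tuples $x$ of nonzero rationals.
\end{definition}

We write $\CT$ for the constant term in the indicated variables. The next lemma combines Kronecker substitution with the standard change of base by residues~\cite{Rob52,Mat}.

\begin{lemma}[Operations on families]\label{lem:calc}\leavevmode
\begin{enumerate}
\item[(i)] Concise families are closed under sums, products, and the substitutions $X\mapsto2X$ and $X\mapsto X^{-1}$. They are closed under $P\mapsto P^n$ and $P\mapsto\sum_{i<n}P^i$ for unary $n$.
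\item[(ii)] For unary $j$, the coefficient of $Y^j$ in a concise family is a concise family in the remaining variables.
\item[(iii)] A bounded univariate family is concise if $(a,b)\mapsto P_a(2^b)$ is concise for unary $b$ above some fixed polynomial in $\|a\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), boundedness is preserved because the number of variables is fixed. The values are given by rational arithmetic; a geometric sum is $(P^n-1)/(P-1)$, or $n$ where $P=1$.

For (ii) and (iii), fix the values of any other variables. Clearing denominators and negative exponents leaves $Q(Y)=\sum_{i\le D}q_iY^i\in\Z[Y]$, with $D$ and all $\len(q_i)$ polynomially bounded. Take $B=2^b$ with $b$ a sufficiently large polynomial in the size of the arguments. The integer nearest to $Q(B)/B^j$ is $\sum_{i\ge j}q_iB^{i-j}$. Its residue of least absolute value modulo $B$ is $q_j$, which proves (ii). For integers $u$ and $v\ge1$,
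\[
 v^DQ(u/v)\equiv v^DQ(B)\pmod{vB-u}.
\]
The left side is independent of $B$ and has polynomial length. It is therefore the residue of least absolute value of the right side, which proves (iii).
\end{proof}

\section{Squaring with a Constant Number of Divisibilities}\label{sec:ladder}

The first gadget is a variant of the Fermat ladder of~\cite{BCP}. Its ratios are $B-1$ instead of $B+1$, which makes exclusion atoms unnecessary.

\begin{lemma}[One stage]\label{lem:stage}
Let $B=2^{2^j}$, let $u,w$ be positive integers, and put $v=Bu$. The atoms
\begin{equation}\label{eq:stage}
 w\mid u,\qquad u+w\mid v,\qquad u+2w\mid u+v
\end{equation}
hold exactly when $u=(B-1)w$. In that case $u+v+w=B^2w$.
\end{lemma}

\begin{proof}
By the first atom, $u=(R-1)w$ with $R\ge2$. The second gives $R\mid B(R-1)$, so $R=2^s$ with $1\le s\le2^j$. The third gives $R+1\mid(B+1)(R-1)$. Since $R$ is even, $R+1\mid B+1$.

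Write $2^j=qs+r$ with $0\le r<s$. Modulo $2^s+1$, we have $B+1\equiv1+(-1)^q2^r$, whose absolute value is less than $2^s+1$. Hence $r=0$ and $q$ is odd. As $q\mid2^j$, we get $q=1$ and $R=B$. The converse and the last identity follow by substitution.
\end{proof}

\begin{corollary}[Ladder]\label{cor:ladder}
For $j\ge0$ and $k\ge1$, there is an existentially quantified conjunction $\Lad_{j,k}(v)$ that holds exactly when $v=2^{2^{j+k}}$. It has $O(k)$ variables and atoms, and size $O(2^j+k\log(k+1))$.
\end{corollary}

\begin{proof}
Use positive variables $u_i,v_i$ for $0\le i\le k$, with $v_0=2^{2^j}u_0$. For $i<k$, impose \eqref{eq:stage} on $(u,v,w)=(u_i,v_i,u_{i+1})$, together with $v_{i+1}=u_i+v_i+u_{i+1}$. Then $v_i=2^{2^{j+i}}u_i$ by induction. Add $u_k=1$ and $v=v_k$. The choice $u_i=(2^{2^{j+i}}-1)u_{i+1}$ gives a solution.
\end{proof}

The second gadget uses the identity $\operatorname{lcm}(X,X+1)=X^2+X$, as in~\cite{Rob49}.

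\begin{lemma}[Bounded squaring]\label{lem:square}
Let variables hold the values $G\ge1$ and $G^2$. A fixed conjunction defines $y=x^2$ for all $|x|\le G/8$.
\end{lemma}

\begin{proof}
For each $X\in\{G+x,G-x\}$, introduce $Y$ with
\[
 X\mid Y,\qquad X+1\mid Y+X,\qquad 3G^2\le4Y,\qquad 3Y\le4G^2.
\]
The divisibilities say that $Y\equiv X^2\pmod{X(X+1)}$. The allowed interval contains $X^2$ and has length $7G^2/12<49G^2/64<X(X+1)$. Thus $Y=X^2$. If $Y_+,Y_-$ are the two values, impose $2y=Y_++Y_--2G^2$.
\end{proof}

\section{Logarithms, Binomial Series, and Sums}\label{sec:log}

This section shows that $\sum_{n<M}G(n)y^n$ is concise whenever $G$ is a concise family of integer polynomials.

\begin{lemma}[Logarithm]\label{lem:log}
There is a concise rational-valued function $\Lambda(s,x)$, for unary $s\ge1$ and rational $x\in[1,2]$, such that $|\Lambda(s,x)-\pi^{-1}\log x|\le2^{1-s}$.
\end{lemma}

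\begin{proof}
Put $z=1-1/x\in[0,1/2]$, $M=s+1$, and $\sigma(U)=(2-U-U^{-1})/4$. Define
\[
 \Lambda(s,x)=M\,\CT_{U,V,W}\Biggl[\ \sum_{r<s}\bigl(\sigma(U)(1-\sigma(W))\bigr)^r\ \cdot\ \sum_{j=1}^s\bigl(z\,\sigma(V)^M\sigma(W)^M\bigr)^j\Biggr].
\]
This function is concise by Lemma~\ref{lem:calc}.

Since $\sigma(e^{2i\theta})=\sin^2\theta$, constant terms are means over $[0,\pi]$. In particular, $\CT\sigma(U)^r=c_r:=\binom{2r}r4^{-r}$. With $C(t)=\sum_{r<s}c_rt^r$, we obtain
\[
 \Lambda(s,x)=M\sum_{j=1}^sz^j\,\langle\sin^{2Mj}\theta\rangle\,\langle\sin^{2Mj}\theta\cdot C(\cos^2\theta)\rangle.
\]
The $c_r\le1$ are the Taylor coefficients of $(1-t)^{-1/2}$. Hence $0\le(1-t)^{-1/2}-C(t)\le t^s/(1-t)$ for $0\le t<1$. For $m\ge s+1$ and $\theta\in[0,\pi]$, this gives
\[
 \bigl|\sin^{2m}\theta\cdot C(\cos^2\theta)-\sin^{2m-1}\theta\bigr|\le\sin^{2m-2}\theta\,\cos^{2s}\theta\le4^{-s}.
\]
Apply this and \eqref{eq:wallis} with $m=Mj$. We find that $\Lambda(s,x)$ differs from $\pi^{-1}\sum_{j\le s}z^j/j$ by at most $M4^{-s}\le2^{-s}$. The remaining terms of $\log x=\sum_jz^j/j$ sum to at most $2^{-s}$.
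\end{proof}

In the next lemma the upper entry $C$ is binary. The factor $\pi^{-1}$ does no harm, because we only compare logarithms.

\begin{lemma}[Binomial series]\label{lem:binom}
For binary $C\ge1$ and unary $M$, the family $\beta_{C,M}(Y)=\sum_{j\le M}\binom CjY^j$ is concise. So are the function $M!$ and the family $\varphi_M(X)=X(X-1)\cdots(X-M+1)$.
\end{lemma}

\begin{proof}
The coefficients of $\beta_{C,M}$ are at most $C^M$, so the family is bounded. By Lemma~\ref{lem:calc}(i) and (iii), it suffices to define the value of the reversed polynomial,
\[
 R=\sum_{j\le M}\binom CjQ^{M-j},
\]
at integers $Q\ge200C^{M+1}$. Put $\xi=Q^M(1+1/Q)^C$. Then $Q^M\le R\le\xi<2Q^M$ and
\[
 \xi-R\le\sum_{j>M}C^jQ^{M-j}\le2C^{M+1}/Q\le1/100.
\]
For an integer $R'\in[Q^M,2Q^M]$, consider
\[
 \delta(R')=\pi^{-1}\bigl|\log(R'/Q^M)-C\log(1+1/Q)\bigr|=\pi^{-1}|\log R'-\log\xi|.
\]
By the mean value theorem, $\delta(R)\le1/(300Q^M)$, whereas $\delta(R')\ge1/(7Q^M)$ for $R'\ne R$. Choose a polynomially bounded $s$ with $(C+1)2^{1-s}\le1/(100Q^M)$. Then $R$ is the only integer $R'\in[Q^M,2Q^M]$ satisfying
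\[
 \bigl|\Lambda(s,R'/Q^M)-C\Lambda(s,1+1/Q)\bigr|\le1/(10Q^M).
\]
This is a concise definition. The number $\xi$ is not among its witnesses.

Coefficient extraction now gives $\binom CM$. Robinson's formula $M!=\lfloor C^M/\binom CM\rfloor$~\cite{Rob52} holds for $C=2^{(M+2)^2}$, because the ratio lies between $M!$ and $M!/(1-M^2/C)<M!+1$. Finally, $\varphi_M(C)=M!\binom CM$ for $C\ge1$, so Lemma~\ref{lem:calc}(iii) applies to $\varphi_M$.
\end{proof}

\begin{lemma}[Summation]\label{lem:sum}
Let $G_a\in\Z[X]$ be a concise family. For unary $M\ge1$ and binary $y\ge2$, the function $(a,M,y)\mapsto\sum_{n<M}G_a(n)y^n$ is concise.
\end{lemma}

\begin{proof}
Consider the integer polynomial
\[
 g(X)=G_a(X)\sum_{j\le M}M!\binom Xj(y-1)^j.
\]
By the binomial theorem, $g(n)=M!\,G_a(n)y^n$ for $0\le n<M$. At an integer $B\ge M$, its value is $G_a(B)\,M!\,\beta_{B,M}(y-1)$, which is concise. The quantity
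\[
 \frac{\varphi_M'(B)}{\varphi_M(B)}=\sum_{n<M}\frac1{B-n}
\]
is concise too. Indeed, $\varphi_M(B+Z)$ is a concise family in $Z$ by Lemma~\ref{lem:calc}(iii), and $\varphi_M'(B)$ is its coefficient of $Z$.

Since $B-n$ divides $g(B)-g(n)$,
\[
 g(B)\frac{\varphi_M'(B)}{\varphi_M(B)}\equiv\eta:=\sum_{n<M}\frac{g(n)}{B-n}\pmod1.
\]
The sum $A=\sum_{n<M}|g(n)|$ has polynomial length. Choose $B>4(M+1)(A+1)$ to be a power of two of polynomial length. Then $|\eta|\le A/(B-M)<1/2$, so subtracting the nearest integer from the left side gives $\eta$. Moreover,
\[
 \Bigl|B\eta-\sum_{n<M}g(n)\Bigr|\le\frac{AM}{B-M}<\frac12.
\]
Round $B\eta$ and divide by $M!$.
\end{proof}

\section{Encoding Bit Strings by Primes: $\DD=\NP$}\label{sec:primes}

For unary $N\ge4$, put $F=(2N)!/N!$. Call $d\ge1$ \emph{admissible} if $d\mid F$ and $\gcd(d,N!)=1$. This is a concise condition. The admissible numbers are exactly the products of distinct primes from $(N,2N]$.

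\begin{lemma}[Recovering the prime factors]\label{lem:select}
For admissible $d$, the family $P_{N,d}(Y)=\sum_{p\mid d}Y^p$, where $p$ ranges over primes, is concise.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:calc}(iii), it suffices to define $V=P_{N,d}(y)$ for $y=2^b$ with unary $b\ge1$. Put $w=N(2b+1)$ and $e=w^2$, so that $V<2^w$. Define
\[
 \theta_n=2^{-w}(1-n^{-w})^w\,y^n=\frac{(n^w-1)^w\,y^n}{2^w\,n^e},
 \qquad
 \Theta=\sum_{N<n\le2N}\theta_n.
\]
The number $(2n)^e\theta_n$ is an integer for every $n$, and $n^e\theta_n$ is an integer for odd $n$.

\step{The weight $\Theta$ is concise}
The polynomial $\varphi_N(2N-X)$ has constant term $F$ and vanishes at the integers of $(N,2N]$. Hence
\[
 I(X)=\bigl(F-\varphi_N(2N-X)\bigr)/X
\]
lies in $\Z[X]$ and satisfies $I(n)=F/n$ at those integers. It is a concise family by Lemmas~\ref{lem:binom} and~\ref{lem:calc}(iii). Therefore
\[
 2^wF^e\,\Theta=\sum_{N<n\le2N}\bigl(F^w-I(n)^w\bigr)^wy^n
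\]
is a difference of two sums covered by Lemma~\ref{lem:sum}.

\step{Selecting the terms}
The numbers $d$ and $2F/d$ are coprime. Let $\epsilon\in[0,(2F)^e)$ be the unique integer with
\[
 \epsilon\equiv1\pmod{d^e},\qquad \epsilon\equiv0\pmod{(2F/d)^e}.
\]
It is a concise function of $N,d,b$. Let $n\in(N,2N]$. If $n$ is a prime factor of $d$, then $n$ is odd and $n^e\mid\epsilon-1$, so $\epsilon\theta_n\equiv\theta_n\pmod1$. Otherwise $n$ is coprime to $d$, since all prime factors of $d$ exceed $N$. In that case $(2n)^e\mid\epsilon$ and $\epsilon\theta_n\in\Z$. Consequently,
\[
 \epsilon\Theta\equiv\sum_{p\mid d}\theta_p\pmod1.
\]
Finally,
\[
 0\le V-2^w\sum_{p\mid d}\theta_p\le Vw4^{-w}<1.
\]
In particular $\sum_{p\mid d}\theta_p\in[0,1)$, and so $V=\bigl\lceil2^w(\epsilon\Theta-\lfloor\epsilon\Theta\rfloor)\bigr\rceil$.
\end{proof}

The exponents available so far are primes. To reach consecutive positions, we use a consequence of Ingham's theorem~\cite{Ing}: for every sufficiently large $x$, the interval $(x,x+x^{2/3}]$ contains a prime.

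\begin{proposition}\label{prop:and}
Bitwise conjunction $(x,x')\mapsto x\band x'$ on $\N$ is concise.
\end{proposition}

\begin{proof}
Let $T=T_0+\len(x)+\len(x')$ for a sufficiently large constant $T_0$. Put $\Delta=4T^2$ and $N=\Delta T$. Since $\Delta=(2N)^{2/3}$, each block $(N+i\Delta,N+(i+1)\Delta]$ with $0\le i<T$ contains a prime. For admissible $d$, define
\[
 A_d(Y)=\CT_Z\Bigl[P_{N,d}(Z^{-1})\,Z^{N+1}\sum_{r<\Delta}Z^r\sum_{i<T}(YZ^\Delta)^i\Bigr].
\]
This family is concise. Its coefficient $a_i$ of $Y^i$ counts the prime factors of $d$ in block $i$. Every polynomial of degree less than $T$ with coefficients in $\{0,1\}$ therefore occurs as some $A_d$.

The coefficients of $A_d$ lie in $\{0,1\}$ exactly when $\sum a_i^2=\sum a_i$, that is, when
\[
 \CT_Z\bigl[A_d(Z)A_d(Z^{-1})\bigr]=A_d(1).
\]
Guess admissible $d,d'$ that pass this test and satisfy $A_d(2)=x$ and $A_{d'}(2)=x'$. They exist and have polynomial length. For every such choice,
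\[
 x\band x'=\CT_Z\bigl[A_d(2Z)A_{d'}(Z^{-1})\bigr].\qedhere
\]
\end{proof}

The remaining step is known in substance~\cite{JM}. We include a short proof.

\begin{theorem}\label{thm:concise}
Every relation $R\subseteq\Z^r$ in $\NP$ is concise.
\end{theorem}

\begin{proof}
Using a polynomial pairing function and a case distinction on signs, we may assume $R\subseteq\N$. Fix a one-tape nondeterministic polynomial-time machine for $R$ that reads its input $a$ least significant digit first. Take the Cook--Levin tableau~\cite[Section~7.4]{Sip}, a $t\times t$ array over a fixed alphabet with $t$ polynomial in $\len(a)$. The machine accepts exactly when some array has the initial configuration as its first row, has only legal $2\times3$ windows, and contains the accepting state.

For each symbol $\gamma$, guess $x_\gamma\ge0$ whose bit $it+j$ marks whether cell $(i,j)$ holds $\gamma$. These numbers describe an array exactly when their pairwise conjunctions vanish and their sum is $2^{t^2}-1$.

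The first row consists of a border symbol, the initial state, the input, blanks, and a border symbol. It is enforced by prescribing each $x_\gamma\bmod2^t$. The value is $4a$ for the digit $1$, it is $4(2^{\len(a)}-1-a)$ for the digit $0$, and it is a sum or difference of at most two powers of two for each other symbol.

The number $\mu=(2^{t-2}-1)\sum_{i<t-1}2^{it}$ marks the upper left cells of windows. For each illegal window $(\gamma_{uv})_{u<2,v<3}$, require that the bitwise conjunction of $\mu$ and the six numbers $\lfloor x_{\gamma_{uv}}/2^{ut+v}\rfloor$ be zero. Finally, require $x_\gamma>0$ for the accepting state $\gamma$. There is a fixed number of conditions, and each is concise by Proposition~\ref{prop:and}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:DNP}]
Let $R\subseteq\N$ be in $\NP$, and take $P$ and $c$ from Theorem~\ref{thm:concise} and Lemma~\ref{lem:pow}. Substitute $\omega=a+c_0$ and put $q(n)=(\len(c_0)+2n)^c$. For a sufficiently large constant $c_0$, we have $q(\len(a))\le\omega$ for all $a\in\N$. Thus $a\in R$ exactly when $P=0$ has a solution with all $|z_i|<2^{q(\len(a))}$. Write each $z_i$ as a difference of two natural numbers below this bound.
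\end{proof}

\section{Normalization with Controlled Heights}\label{sec:norm}

The \emph{rank} of an EPAD formula is the dimension of the rational span of the constant $1$ and all terms of its divisibility atoms, negated or not. This section proves the following bound.

\begin{theorem}\label{thm:rank}
Satisfiability of EPAD formulas of size $n$ and rank $\rho$ is decidable in nondeterministic time $2^{O(\rho)}n^{O(1)}$.
\end{theorem}

\subsection{Increasing Systems and Certificates}

Consider a system $\Psi=\bigwedge_if_i\mid g_i$ of affine integer forms over an ordered list of variables. We call the $f_i$ its \emph{divisors}, and require them to be nonzero at a solution. A rational subspace $U$ of forms is \emph{closed} if $f_i\in U$ implies $g_i\in U$. Write $\cl(U)$ for the least closed subspace containing $U$.

A nonconstant form $f$ is \emph{isolated} if the only forms of $\cl(\Q f)$ that involve no variable above the leading variable of $f$ are the multiples of $f$. In particular, $\cl(\Q f)$ then contains no nonzero constant. The system is \emph{increasing} if all its nonconstant divisors are isolated. This can be tested in polynomial time by linear algebra.

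\begin{theorem}[{\cite[Theorem~4 and Proposition~2]{DHMP}}]\label{thm:dhmp}
An increasing system that has a solution over $\Z$ has a solution over $\N$. Satisfiability of increasing systems is in $\NP$.
\end{theorem}

The definition in~\cite{DHMP} uses a $\Z$-module whose rational span is $\cl(\Q f)$, so our condition implies theirs. Their local-to-global theorem assumes only solutions modulo primes, which an integer solution provides.

Given a formula, first guess the truth values of its atoms, the signs of its divisors, and a direction for each false equality. Replace atoms with zero divisor by linear conditions, and change the sign of negative divisors. We are left with a conjunction $\Sigma$ of inequalities $\ell\ge0$ and literals $f\mid g$ and $f\nmid g$. For each divisor $f$, of either kind of literal, it contains $f-1\ge0$. Its size is polynomial in $n$ and its rank is at most $\rho$.

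A \emph{certificate} for $\Sigma$ consists of an affine integer substitution $x=x(\lambda)$ in ordered variables $\lambda$ and, for each literal $f\nmid g$, an integer $D\ge1$ and affine integer forms $z(\lambda),r(\lambda)$. Its system $\Psi$ contains the substituted positive literals and, for each negated literal, the atoms
\begin{equation}\label{eq:neg}
 z\mid Df,\qquad z\mid Dg-r.
\end{equation}
The certificate is \emph{valid} if the following conditions hold.
\begin{enumerate}
\item The substituted inequality forms, and all forms $r-1$ and $z-r-1$, have nonnegative coefficients and constant terms.
\item The system $\Psi$ is increasing and has an integer solution.
\end{enumerate}

By Theorem~\ref{thm:dhmp}, validity is in $\NP$, and a valid certificate has a solution $\lambda$ over $\N$. Then $x(\lambda)$ satisfies $\Sigma$: if $f\mid g$ held for a negated literal, \eqref{eq:neg} would give $z\mid r$, although $0<r<z$. It remains to show that a satisfiable $\Sigma$ has a valid certificate of size $2^{O(\rho)}n^{O(1)}$.

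\subsection{The Cost of One Quotient Equation}

Identify affine forms in $d$ variables with vectors of $\Q^{d+1}$, by writing the constant $1$ as a coordinate $x_0$. Let $|\cdot|$ be the Euclidean norm. The \emph{height} $H(U)\ge1$ of a rational subspace is the covolume of $U_\Z=U\cap\Z^{d+1}$, with $H(0)=1$. We use three standard facts~\cite[Chapter~I]{Schm}.
\begin{enumerate}
\item[(H1)] If $g\notin U$ is integral and $\iota$ is the index of $U_\Z+\Z g$ in $(U+\Q g)_\Z$, then $\iota\,H(U+\Q g)\le H(U)\,|g|$.
\item[(H2)] $H(U^\perp)=H(U)$ and $H(U\cap U')\le H(U)H(U')$.
\item[(H3)] By Cramer's rule, $U$ is spanned by integer vectors with entries of absolute value at most $H(U)$.
\end{enumerate}

\begin{lemma}[Denominators]\label{lem:denom}
Let $a$ be an integer point satisfying the atoms $f_i\mid g_i$. Let $E$ be a subspace of forms vanishing at $a$, and let $f$ be an integer form with $f(a)\ne0$. If $f$ and all $g_i$ have norm at most $L$, there is a positive integer $D\le H(E)L^{d+1}$ such that $f(a)\mid Dg(a)$ for every integer form $g\in\cl(E+\Q f)$.
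\end{lemma}

\begin{proof}
Build the closure as $E=U_0\subsetneq U_1\subsetneq\dots\subsetneq U_t$, where $t\le d+1$. The first step adjoins $f$, and each later step adjoins some $g_i$ whose divisor $f_i$ is already present. Let $\iota_j$ be the index in (H1) at step $j$. Let $\gamma_j$ be the greatest common divisor of the values at $a$ of the integer forms in $U_j$.

We have $f(a)\mid\iota_1\gamma_1$. At a later step, $\gamma_{j-1}\mid f_i(a)\mid g_i(a)$. Thus $\gamma_{j-1}$ divides all values on a sublattice of index $\iota_j$ in $(U_j)_\Z$, and $\gamma_{j-1}\mid\iota_j\gamma_j$. It follows that $f(a)\mid D\gamma_t$ for $D=\prod_j\iota_j$. By (H1),
\[
 D\le\prod_{j=1}^t\frac{L\,H(U_{j-1})}{H(U_j)}\le H(E)L^{d+1}.\qedhere
\]
\end{proof}

Now fix a solution $a=(1,a_1,\dots,a_d)$ of $\Sigma$. Closures refer to the positive literals of $\Sigma$. Let $S$ be the span of $x_0$ and the terms of all divisibility literals, so that $\dim S\le\rho$.

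List $x_0$, the inequality forms, all divisors, and, for each $i$, one of $\pm x_i$ that is nonnegative at $a$. Sort the list so that $0\le\ell_1(a)\le\dots\le\ell_m(a)$, with $x_0$ before the divisors. The \emph{constraint forms} are $\ell_1,\ell_2-\ell_1,\dots,\ell_m-\ell_{m-1}$. Call the constraint forms, the listed forms, and all dividends \emph{small}. Let $L\ge1$ bound their norms, and put $\beta=(2(d+1)L)^{d+1}$. Then $\log\beta=n^{O(1)}$.

For a subspace $E\subseteq S$ vanishing at $a$, put $h=\beta H(E)$. By (H1), any subspace spanned by $E$ and small forms has height at most $h$. Define
\[
 K=\{v\in\mathbb R^{d+1}:\ 0\le\ell_1(v)\le\dots\le\ell_m(v),\ \ e(v)=0\text{ for all }e\in E\}.
\]
This is a pointed rational cone containing $a$. The forms vanishing on a face are spanned by $E$ and the constraint forms vanishing on that face~\cite[Chapter~8]{Schr}. They therefore form a subspace of height at most $h$. By (H2), each extreme ray of $K$ has an integer generator of norm at most $h$.

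If $f$ is $x_0$ or a divisor, let $K_f$ be the face $K\cap\{f=0\}$, and let $W_f$ be the space of forms vanishing on it. Because the list is sorted, these faces form a chain whose largest member is $K_{x_0}$. We claim that
\begin{equation}\label{eq:bound}
 |g(a)|\le h\,|g|\,f(a)\qquad\text{for all }g\in W_f.
\end{equation}
Indeed, $a$ is a nonnegative combination of the ray generators $v$. For each of them, either $f(v)=g(v)=0$, or $f(v)\ge1$ and $|g(v)|\le h|g|$.

Put $U_{x_0}=S$, and put $U_f=\cl(E+\Q f)\subseteq S$ for each divisor $f\notin W_{x_0}$. Call $E$ \emph{final} if
\begin{equation}\label{eq:final}
 U_f\cap W_f=E+\Q f\qquad\text{for $f=x_0$ and for every divisor $f\notin W_{x_0}$.}
\end{equation}
The inclusion from right to left always holds.

\begin{lemma}[Height growth]\label{lem:growth}
There is a final $E$ with $h\le\beta^{6^\rho}$.
\end{lemma}

\begin{proof}
Start with $E=0$ and $h=\beta$. Suppose that \eqref{eq:final} fails for $f$. By (H2) and (H3), there is an integer form $g\in U_f\cap W_f$ outside $E+\Q f$ with $|g|\le(d+1)h^2$.

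There is a positive integer $D\le h$ for which $q=Dg(a)/f(a)$ is an integer. For $f=x_0$ take $D=1$, and otherwise use Lemma~\ref{lem:denom}. By \eqref{eq:bound}, $|q|\le h^2|g|$. The form $e=Dg-qf$ lies in $S\setminus E$, vanishes at $a$, and satisfies
\[
 |e|\le2h^2|g|L\le2(d+1)Lh^4\le h^5.
\]
By (H1), replacing $E$ by $E+\Q e$ replaces $h$ by at most $h^6$. This can happen at most $\dim S\le\rho$ times.
\end{proof}

\subsection{Constructing the Certificate}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $E$ from Lemma~\ref{lem:growth}. We construct a valid certificate of size polynomial in $n$ and $\log h\le6^\rho n^{O(1)}$.

\step{The substitution}
Extend the chain of faces $K_f$ to a maximal chain of faces
\[
 K_{x_0}=C_0\supsetneq C_1\supsetneq\dots\supsetneq C_s=\{0\},
\]
where $\dim C_j=s-j$. Choose an integer ray generator $p_j\in C_{j-1}\setminus C_j$ of norm at most $h$. Then $p_{j+1},\dots,p_s$ is a basis of the span of $C_j$. The lattice $\sum_j\Z p_j$ has index $\Delta\le h^d$ among the integer points of its span.

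Write $a$ as a nonnegative combination of at most $d+1$ integer ray generators of $K$ of norm at most $h$. Those with $x_0\ge1$ have coefficient at most $1$. The others lie in $C_0$; reduce their coefficients modulo $\Delta$. This gives an integer point $b\in K$ with
\[
 x_0(b)=1,\qquad |b|\le(d+1)h^{d+1},\qquad a=b+\sum_j\lambda_j^*p_j\quad\text{for some }\lambda^*\in\Z^s.
\]
Substitute $x=b+\sum_j\lambda_jp_j$, with the variables ordered by index. Write $\widehat g=g(b)+\sum_jg(p_j)\lambda_j$ for the substituted form. The listed forms are nonnegative on $K$, so they acquire nonnegative coefficients and constant terms. The point $\lambda^*$ satisfies all substituted literals.

\step{Divisors become isolated}
If $g\in S$ and $\widehat g=0$, then $g\in S\cap W_{x_0}=E+\Q x_0$. Since $g(b)=0$, we get $g\in E$.

Let $f$ be a divisor with $\widehat f$ nonconstant, so that $f\notin W_{x_0}$. The image $\widehat{U_f}$ is closed for the substituted positive literals. Indeed, if $\widehat{f_i}=\widehat u$ with $u\in U_f$, then $f_i-u\in E$, so $f_i\in U_f$ and $g_i\in U_f$.

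We have $K_f=C_j$ for some $j\ge1$. The leading variable of $\widehat f$ is then $\lambda_j$, and $\widehat g$ involves no later variable exactly when $g\in W_f$. By \eqref{eq:final}, $\widehat f$ is isolated. This applies to the divisors of both kinds of literal.

\step{Negated literals}
We now drop the hats and work with forms in $\lambda$. For a literal $f\nmid g$, put $U=\cl(\Q f)$. There are three cases.

\emph{Case 1: $f$ is constant.} Take $D=1$, $z=f$, and $r=g(\lambda^*)\bmod f$. The new atoms have constant divisors, which do not belong to the closure of an isolated form.

\emph{Case 2: $f$ is nonconstant and $g=u+c$ with $u\in U$ and $c\in\Q$.} Since $1\notin U$, the constant $c$ is unique. It has polynomial length by linear algebra. Apply Lemma~\ref{lem:denom} to the substituted system with $E=0$, after clearing the denominator of $c$. We obtain $D\ge1$ of polynomial length such that $t=Dc$ and $q=Du(\lambda^*)/f(\lambda^*)$ are integers.

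Let $\sigma=q\bmod D$. If $\sigma=0$, then $t\ne0$, because $f\nmid g$ at $\lambda^*$. If $\sigma=0$ and $t<0$, use $\sigma=D$ instead. Put
\[
 z=Df,\qquad r=\sigma f+t.
\]
Then $Dg-r=Du-\sigma f$, so \eqref{eq:neg} holds at $\lambda^*$. The new divisor is a multiple of $f$ and the new dividends lie in $U$. Hence no closure changes, and $z$ is isolated.

The forms $r-1$ and $z-r-1$ have nonnegative coefficients and constant terms as soon as the constant term of $f$ exceeds $|t|$. We ensure this for all such literals at once by translating every $\lambda_j$ by an integer larger than all the $|t|$. The translation preserves nonnegativity of coefficients, isolation, and the existence of an integer solution.

\emph{Case 3: $f$ is nonconstant and $g\notin U+\Q$.} Introduce fresh variables $\mu,\nu$, placed below all the $\lambda_j$. Take
\[
 D=1,\qquad r=1+\mu,\qquad z=2+\mu+\nu.
\]
The integer solution extends by setting $z=f(\lambda^*)$ and $r=g(\lambda^*)\bmod f(\lambda^*)$. The closures of the other divisors do not contain $z$, so they do not change.

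The space $\Q z+U+\Q(g-r)$ is closed. To see this, compare coefficients of $\nu$ and then of $\mu$: any divisor other than $z$ in this space lies in $U$. Suppose that an element $\alpha z+u+\gamma(g-r)$ of the space involves no $\lambda_j$. Then $u+\gamma g$ is constant, which forces $\gamma=0$ and then $u=0$. Thus $z$ is isolated.

The resulting certificate is valid and has the required size.
\end{proof}

\section{The Complexity of EPAD Satisfiability}\label{sec:final}

We first combine the gadgets of Section~\ref{sec:ladder} with Theorem~\ref{thm:concise}.

\begin{proposition}[Defining $\NP$ relations on long integers]\label{prop:define}
For every relation $R\subseteq\Z^r$ in $\NP$, there is a constant $c$ with the following property. Given $j\ge0$ and $k\ge1$, put $T=2^{2^{j+k}}$. In time polynomial in $2^j+k$, one can construct an existentially quantified EPAD conjunction that defines $R\cap[-T,T]^r$. It has $O(k)$ variables and atoms, and size $O(2^{cj}+k\log(k+1))$.
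\end{proposition}

\begin{proof}
Take $P(\omega,a,\mathbf z)$ from Theorem~\ref{thm:concise} and Lemma~\ref{lem:pow}. Put $\omega=2^{c(j+k)}$, which we write in binary. For a sufficiently large constant $c$, the length bound in Lemma~\ref{lem:pow}(i) is at most $\omega$ for all $a\in[-T,T]^r$. For these $a$, the relation $R(a)$ holds exactly when $P=0$ has a solution bounded by $\Gamma=2^\omega$.

Define $T$ by $\Lad_{j,k}$ and $\Gamma$ by $\Lad_{cj,ck}$. Impose $|a_i|\le T$ and $|z_i|\le\Gamma$. By the identity $2xy=(x+y)^2-x^2-y^2$, a fixed sequence of linear equations and squarings evaluates $P$. For some constant $c'$, all intermediate values have absolute value at most $G/8$, where $G=\Gamma^{2^{c'}}$. Define $G$ and $G^2$ by $\Lad_{cj,ck+c'}$ and $\Lad_{cj,ck+c'+1}$. Express each squaring by Lemma~\ref{lem:square}, and require the result to be zero. Induction along the evaluation shows that every value is correct.

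The formula consists of four ladders and a fixed number of further atoms. Corollary~\ref{cor:ladder} gives the bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The rank of a formula is at most $2k+1$ if it has $k$ divisibility atoms, and at most $k+1$ if it has $k$ variables. Thus (a) follows from Theorem~\ref{thm:rank}.

For (b), let a nondeterministic machine accept the language in time $2^{O(\kappa(n))}n^{O(1)}$. Encode a word $w$ by the integer $a$ with binary expansion $1w$. The relation
\[
 R(a,T)\iff\text{the machine accepts the word encoded by $a$ within $\len(T)$ steps}
\]
is in $\NP$. For an input of length $n$, choose $j=O(\log n)$ and $k=O(\kappa(n))$ such that $2^{j+k}$ exceeds both $n+1$ and the running time. Take the formula of Proposition~\ref{prop:define} for $R$, fix $a$ by an equation, and add $\Lad_{j,k}(T)$. This conjunction is satisfiable exactly when the machine accepts $w$. It has $O(\kappa(n))$ variables and atoms, and is constructed in polynomial time.
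\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
A string of length $n$ contains only $O(n/\log n)$ distinct variable names. Both upper bounds therefore follow from Theorem~\ref{thm:main}(a).

By the nondeterministic time hierarchy theorem~\cite{SFM}, there is a language $\mathcal L$ in $\NTIME(2^m)$ but not in $\NTIME(2^{m/2})$. Apply the preceding reduction with $j=0$ and $k=m+O(1)$. It maps an input of length $m$ to a formula with $O(m)$ variables and atoms and of size $O(m\log m)$. An algorithm running in time $2^{\varepsilon n/\log n}$ would decide $\mathcal L$ in nondeterministic time $2^{O(\varepsilon m)}$. This is impossible for small $\varepsilon$, which proves (i).

For (ii), suppose that formulas with at most $\kappa(n)$ divisibility atoms, or variables, are decidable in nondeterministic time $n^c$. Pad the same formula to size $n=\Theta(2^{m/(4c)})$ with a true inequality between constants. Since $\kappa(n)/\log n\to\infty$, the padded formula obeys the restriction for all large $m$. This places $\mathcal L$ in $\NTIME(2^{m/2})$, a contradiction.
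\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fepad}]
Suppose that $f$ has such a transducer. Let $R(a,y,T)$ say that some accepting run on the word encoded by $a$ takes at most $\len(T)$ steps and outputs $y$. This relation is in $\NP$. Apply Proposition~\ref{prop:define} with $j=0$ and with $k$ a sufficiently large polynomial in $n$. Add $\Lad_{0,k}(T)$, and express $a$ as an affine term in the $n$ input bits. The resulting formula defines the graph of $f$.

Conversely, let $f\in\FEPAD$, and substitute the input into its defining formula. A satisfiable EPAD formula has a solution of exponential bit length~\cite{LOW}. A transducer can guess such a solution, check it, and print the value of the output variable, which equals $f(x)$.
\end{proof}

\end{document}
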